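\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}

\title[Singular sets of anisotropic minimizers]{Anisotropic perimeters near the area\\ and sharp bounds for singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 49Q05, 35B65}

\begin{document}

\begin{abstract}
Almgren, Schoen \& Simon showed that hypersurfaces of $\R^n$ minimizing an integrand close to the area have singular sets of dimension at most $n-8+\alpha$, the required closeness depending on $\alpha>0$. We remove the loss $\alpha$. On a fixed neighborhood of the area integrand, singular sets are $(n-8)$-rectifiable with locally bounded Minkowski content, and the curvature belongs to weak $L^7$. This is unconditional for $n=8,9$. For $n\ge10$ we assume a nondegeneracy property of area minimizing cones in $\R^8$, which follows from their recently announced classification.
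\end{abstract}

\maketitle

\section{Introduction}

In this paper we estimate the singular set of minimizers of the anisotropic perimeter
\begin{equation}\label{per}
P_\Phi(E;\Omega):=\int_{\Omega\cap\partial^*E}\Phi(\nu_E)\,d\Hh^{n-1},\qquad \Omega\subset\R^n .
\end{equation}
The integrand $\Phi$ is positively one-homogeneous, and it is smooth, positive and uniformly elliptic on $\mathbb S^{n-1}$. The case $\Phi(\nu)=|\nu|$ is classical. The singular set then has dimension at most $n-8$ by Federer \cite{Fe}, it is rectifiable by Simon \cite{Si2,Si3}, and it has locally finite measure and Minkowski content by Naber \& Valtorta \cite{NV}. All these results rest on the monotonicity formula, which is not available for \eqref{per}, see Allard \cite{Al}. What is known near the area comes from a compactness argument of Almgren, Schoen \& Simon \cite{ASS}, see also Figalli \cite{Fi}: for every $\alpha>0$ there is a neighborhood of the area integrand on which
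\begin{equation}\label{ass}
\Hh^{n-8+\alpha}(\Sing E)=0 .
\end{equation}
This neighborhood depends on $\alpha$. Thus \eqref{ass} leaves room, arbitrarily close to the area, for Cantor sets of singularities in $\R^8$ and for singular curves of dimension larger than one in $\R^9$. We show that neither occurs.

\begin{definition}
A set $E$ of locally finite perimeter is a minimizer of \eqref{per} in $\Omega$ if $P_\Phi(E;\Omega')\le P_\Phi(F;\Omega')$ whenever $\Omega'$ is open and $E\triangle F\Subset\Omega'\Subset\Omega$. We identify $\partial E$ with the closure of $\partial^*E$, and $\Sing E$ is the set of points of $\Omega\cap\partial E$ near which $\partial E$ is not a smooth hypersurface.
\end{definition}

\begin{theorem}\label{t1}
Let $n\in\{8,9\}$. There are $N\in\mathbb N$ and $\eps,c>0$, depending only on $n$, with the following property. If $\|\Phi-1\|_{C^N(\mathbb S^{n-1})}\le\eps$ and $E$ is a minimizer of \eqref{per} in $B_2$, then $\Sing E$ is countably $(n-8)$-rectifiable and
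\[
\Hh^{n-8}(\Sing E\cap B_1)\le c .
\]
\end{theorem}

In higher dimensions we use a condition which involves neither $\Phi$ nor $n$. It asks that, for the link $M\subset\mathbb S^7$ of every singular perimeter minimizing cone in $\R^8$,
\begin{equation}\label{nd}
\ker(\Delta_M+|A_M|^2)=\{a\cdot\nu\colon a\in\R^8\}.
\end{equation}
In other words, Jacobi fields of degree zero come from translations.

\begin{theorem}\label{t2}
If \eqref{nd} holds, then the conclusion of Theorem \ref{t1} holds for every $n\ge8$.
\end{theorem}

The only known singular minimizing cones in $\R^8$ are those over $\mathbb S^3\times\mathbb S^3$ and $\mathbb S^2\times\mathbb S^4$. They satisfy \eqref{nd}, since on their links $|A_M|^2=6$ and the eigenvalue $6$ of $-\Delta_M$ has multiplicity eight. Halavati, Lihn \& Spolaor have announced that there are no other such cones, as reported in \cite[footnote 4]{SS}. Their classification would make Theorem \ref{t2} unconditional. We have not verified it, and we do not use it.

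The measure bounds come from a finer estimate. For $z\in\partial E$, let $r_E(z)$ be the supremum of the radii $r$ such that $\partial E\cap B_r(z)$ is smooth with second fundamental form $|A|\le1/r$, and let $r_E(z)=0$ at singular points. We set
\[
S_\rho:=\{z\in\partial E\colon r_E(z)\le\rho\},\qquad\rho\ge0 .
\]

\begin{theorem}\label{t3}
In the setting of Theorem \ref{t1} or Theorem \ref{t2}, and for $0<\rho\le1$, the set $S_\rho\cap B_1$ can be covered by $c\rho^{8-n}$ balls of radius $\rho$. In particular,
\[
|\{z\colon\operatorname{dist}(z,\Sing E\cap B_1)<\rho\}|\le c\rho^8,\qquad
\Hh^{n-1}(\{z\in\partial E\cap B_1\colon|A|>1/\rho\})\le c\rho^7 .
\]
\end{theorem}

All the exponents are optimal, as the product of the Simons cone with $\R^{n-8}$ shows.

\subsection{Anisotropy, monotonicity, and singular sets}
For an arbitrary elliptic integrand one has $\Hh^{n-3}(\Sing E)=0$ by \cite{ASS}, while Morgan \cite{Mo} found a singular minimizer in $\R^4$. Whether the lack of monotonicity allows singular sets of fractional dimension larger than $n-4$ is an open question, discussed by De Philippis \& Maggi \cite{DM2} and by De Rosa \cite{DR}. Our theorems address its counterpart near the area, where $n-8$ takes the place of $n-4$. They do not decide it for general integrands.

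Several tools that we use come from the isotropic theory. The alternative between gaps in the singular set and decay of the excess is due to Simon \cite{Si2,Si3}. Quantitative cone splitting and coverings by density drop are taken from Cheeger \& Naber \cite{CN} and from \cite{NV}. The discreteness of the densities of cones in $\R^8$ was used for an induction on the density by Edelen \cite{Ed}.

\subsection{New points in the proof}
Near the area, density ratios are almost monotone over any fixed number of scales. Over many scales the errors may add up. The density may then increase, the approximating cone may drift, and the singular set may keep turning. We deal with this as follows.
\begin{itemize}
\item We consider necks, that is, regions where $\partial E$ is close at every scale to the product of a cone in $\R^8$ with $\R^{n-8}$. The turning of the axis is controlled by an excess built from translations, which remain exact symmetries of \eqref{per}. Failures of decay are charged to the places where the neck ends, so that nothing has to be estimated beyond them.
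\item Without \eqref{nd}, a Jacobi field might change from growing to decaying as the cone drifts. We then estimate differences of high order $m$ along the axis. Their growth rate does not depend on $m$, so interpolation shows that low order derivatives grow slowly. This principle comes from Yomdin's work on volume growth \cite{Yo}.
\item A slow increase of the density along a neck requires many scales with large excess, and is therefore rare. A normalization argument then replaces the induction on the density.
\end{itemize}

\section{Preliminaries and notation}

\subsection{Notation}
We set $k:=n-8$ and write $z=(x,y)\in\R^8\times\R^k$ and $\nu=(\nu_x,\nu_y)$. If $k=0$, then $\R^k$ is a point of unit measure and $(k-1)$-planes are empty. Unless otherwise indicated, $c$ denotes a constant depending only on $n$. We put $E_{p,r}:=(E-p)/r$. Two sets are \emph{$\eta$-close} if $\int_{E\triangle F}e^{-|z|^2}dz\le\eta$. Finally,
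\[
\theta(z,r):=\frac{\Hh^{n-1}(\partial E\cap B_r(z))}{\omega_{n-1}r^{n-1}},\qquad
\Theta(p,r):=\sup_{|z-p|\le10r}\theta(z,r).
\]

\subsection{Compactness}
For $0<\eps\le1/100$, let $\M_\eps$ be the class of minimizers in $B_{1/\eps}$ of integrands with $\|\Phi-1\|_{C^{\lfloor1/\eps\rfloor}(\mathbb S^{n-1})}\le\eps$. Let $\M_0$ be the class of perimeter minimizers in $\R^n$. These classes are invariant under rotations, and under $E\mapsto E_{p,r}$ for $|p|\le50$ and $r\le1/2$. Comparison with balls gives $\Theta(0,1)\le\Lambda\equiv\Lambda(n)$. The next lemma collects the standard compactness and $\eps$-regularity theorems \cite{ASS,Bo,DM1}, combined with Schauder estimates.

\begin{lemma}\label{cpt}
If $E_i\in\M_{\eps_i}$ and $\eps_i\to0$, a subsequence converges in $L^1_{\rm loc}$ to some $E\in\M_0$. The perimeter measures converge weakly. The boundaries converge locally in the Hausdorff sense, and smoothly, with multiplicity one, near regular points of $\partial E$.
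\end{lemma}

In particular the density ratios converge locally uniformly, and limits of points $z_i$ with $r_{E_i}(z_i)\to0$ are singular. Monotonicity in $\M_0$ therefore gives, for every fixed $\alpha>0$ and uniformly for $E\in\M_\eps$,
\begin{equation}\label{amon}
\Theta(p,r)\le\Theta(0,1)+o_\eps(1)\qquad\text{if }|p|\le5,\ \alpha\le r\le1/2 .
\end{equation}
Here $o_\eps(1)\to0$ as $\eps\to0$. If $E\in\M_0$, the regular part of $\partial E$ is analytic and connected \cite{BG}. Hence, if $X$ is a constant field or $X(z)=z-z_0$,
\begin{equation}\label{uc}
X\cdot\nu=0\text{ on a set of positive area}\ \Longrightarrow\ E\text{ is invariant under the flow of }X .
\end{equation}

\subsection{Cones and Jacobi fields}
Let $\mathcal C$ be the set of singular perimeter minimizing cones $K\subset\R^8$ with vertex $0$. Their links $M$ are smooth and connected, and they form a compact family in the smooth topology. By the \L ojasiewicz--Simon inequality \cite{Si1}, their densities form a finite set, see also \cite{Ed}. We call $\mathcal D$ the union of this set with $\{1\}$.

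Let $\lambda_1<\lambda_2\le\dots$ and $\phi_1,\phi_2,\dots$ be the eigenvalues and eigenfunctions of $-\Delta_M-|A_M|^2$. The eigenvalues depend continuously on $K$. Stability and Simons' estimate \cite{Sim} give $-25/4\le\lambda_1\le-6$. The degrees of homogeneous Jacobi fields are
\[
\gamma_i^\pm:=-\tfrac52\pm\sqrt{\tfrac{25}4+\lambda_i},\qquad\text{so that}\quad-\tfrac52\le\gamma_1^+\le-2 .
\]
A \emph{cylinder} is a rotation of $K\times\R^k$ with $K\in\mathcal C$, and its \emph{axis} is its singular set. We write $\mathbf C:=(\partial K\setminus\{0\})\times\R^k$ and $x=r\omega$ with $\omega\in M$.

\begin{lemma}\label{liou}
Let $w$ be a Jacobi field on $\mathbf C$. Assume that, for some $b\ge a>-5/2$ and $C>0$,
\[
\fint_{B_R}\sup_{\omega\in M}|w(r\omega,y)|\,dy\le CR^{1/2}(r^a+r^b)\qquad\text{whenever }R\ge\max\{1,r\}.
\]
Then $w$ does not depend on $y$. Its coefficients $w_i:=\int_Mw\phi_i$ are linear combinations of $r^{\gamma_i^+}$ and $r^{\gamma_i^-}$, with $r^{-5/2}\log r$ as the second function if the exponents coincide.
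\end{lemma}

\begin{proof}
By interior estimates, $r\partial_rw$ satisfies a bound of the same form. The coefficients solve
\[
\partial_r^2w_i+6r^{-1}\partial_rw_i-\lambda_ir^{-2}w_i+\Delta_yw_i=0 .
\]
Let $Z$ be one of the two modified Bessel functions of order $\gamma_i^++5/2$, and let $\varphi\in C_c^\infty(\R^k\setminus\{0\})$. Then $v:=r^{-5/2}\int\varphi(\xi)Z(r|\xi|)e^{\mathrm i\xi\cdot y}d\xi$ solves the same equation and is a Schwartz function of $y$. So
\[
r^6\int_{\R^k}(w_i\partial_rv-v\partial_rw_i)\,dy
\]
does not depend on $r$. If $Z$ is the exponentially decaying function, this quantity tends to zero as $r\to\infty$. If $Z$ is the function bounded near zero, it is $O(r^{a+5/2})$ as $r\to0$. It therefore vanishes in both cases.

At a fixed $r$, we can combine the two cases so that $v=0$ and $\partial_rv$ has any prescribed Fourier transform in $C_c^\infty(\R^k\setminus\{0\})$. Hence $w_i(r,\cdot)$ is a polynomial. It is constant by the bound in $R$, and the equation becomes an ordinary one of Euler type.
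\end{proof}

\subsection{Necks}
We call $E$ \emph{$\eta$-cylindrical} if $E\in\M_\eta$ and $E$ is $\eta$-close to $K\times\R^k$ for some $K\in\mathcal C$. As $\eta\to0$, the boundary of such a set is a smoothly small graph over any given compact part of $\mathbf C$.

Fix a nonzero $\chi\in C_c^\infty((1/2,2))$ with $\chi\ge0$, and put
\[
\mathcal B(E):=\int_{\partial E\cap\{y=0\}}\chi(|x|)\,(x\cdot\nu_x)\,\nu_x\,d\Hh^7\in\R^8 .
\]
Then $\mathcal B(K\times\R^k)=0$. Let $\mathcal B'(w)$ be the derivative of $\mathcal B$ at $K\times\R^k$ along the normal variation $w$. For $a\in\R^8$ we have $\mathcal B'(a\cdot\nu)=\int_{\partial K}\chi\,(a\cdot\nu)\nu$. Since $K$ has an isolated singularity,
\begin{equation}\label{center}
\mathcal B'(a\cdot\nu)=0\ \Longrightarrow\ a=0 .
\end{equation}
By the implicit function theorem and the compactness of $\mathcal C$, there is $c_0>0$ with the following property. If $E$ is $\eta$-cylindrical and $\eta$ is small, the equation $\mathcal B(E-(\xi,0))=0$ has exactly one solution with $|\xi|<c_0$. This solution tends to zero with $\eta$.

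\begin{definition}
An $\eta$-neck consists of a set $E$ and of $1$-Lipschitz maps $\zeta\colon\R^k\to\R^8$ and $\dd\colon\R^k\to(0,\infty)$, with $\dd(y)\ge|y|-1$, such that $E_{(\zeta(y),y),r}$ is $\eta$-cylindrical whenever $\dd(y)/10\le r\le1$.
\end{definition}

For $\dd(y)/10\le2^{-j}\le1$, we define the \emph{center} $\zeta_j(y)$ by
\[
E_j(y):=E_{(\zeta_j(y),y),2^{-j}},\qquad\mathcal B(E_j(y))=0,\qquad|\zeta_j(y)-\zeta(y)|<c_02^{-j}.
\]
It depends smoothly on $y$. Let $Q:=\{1/8\le|x|\le8,\ |y|\le8\}$. We call $(\zeta_j(y),y)+2^{-j}Q$ the \emph{cell} $(y,j)$, and define its \emph{excess} as
\[
\beta_j(y):=\sup_{Q\cap\partial E_j(y)}\big|\nu_y+D\zeta_j(y)^T\nu_x\big| .
\]
On the overlap of two neighboring cells the vectors $\nu_x$ span $\R^8$, uniformly. Thus
\begin{equation}\label{nb}
|D\zeta_j(y)-D\zeta_{j'}(y')|\le c\big(\beta_j(y)+\beta_{j'}(y')\big)\qquad\text{if }|j-j'|\le1,\ |y-y'|\le2^{2-j}.
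\end{equation}
For $j\ge0$ we further set
\[
W_j:=\{\dd\le2^{1-j}\},\qquad e_j:=\zeta_{j+1}-\zeta_j,\qquad\varsigma:=\sup_j\sup_{W_j}\big(\beta_j+\beta_{j+1}+2^j|e_j|\big).
\]
Only finitely many $W_j$ are nonempty, and $\varsigma\le1$ for small $\eta$. If $\dd(y)\le1$, we let $J(y)$ be the largest $j$ with $\dd(y)\le2^{-j}$. Our main estimate is the following.

\begin{proposition}\label{neck}
Assume that $k\le1$ or that \eqref{nd} holds. There is $\eta_1\equiv\eta_1(n)>0$ such that every $\eta_1$-neck satisfies
\begin{equation}\label{nk}
\sum_j\int_{W_j}\beta_j^2\,dy\le c,\qquad\int_{\{\dd\le1\}}|D\zeta_{J(y)}(y)-D\zeta_0(y)|^2\,dy\le c\varsigma .
\end{equation}
\end{proposition}

This is trivial for $k=0$. The other cases are proved in Sections \ref{snd} and \ref{sd}, and both use a count of the places where a neck ends. We call a pair $(y,R)$ \emph{$b$-full} if $R\le1$ and $\dd\le bR$ on $B_{200R}(y)$.

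\begin{lemma}\label{count}
For every integer $l\ge0$ and every $b\in(0,1]$,
\[
\sum_j\big|\{y\in W_j\colon(y,2^{l-j})\text{ is not $b$-full}\}\big|\le cl+cb^{-k}\log(2/b).
\]
\end{lemma}

\begin{proof}
The indices $j<l$ contribute at most $cl$. For $j\ge l$ put $R:=2^{l-j}$ and $F_R:=\{bR/2\le\dd\le203R\}$. If $y\in W_j$ and $(y,R)$ is not $b$-full, then $F_R\cap B_{201R}(y)$ contains a ball of radius $bR/2$. By Fubini's theorem, these points $y$ have measure at most $cb^{-k}|F_R|$. The sets $F_R$ lie in $\bar B_{204}$ and overlap at most $c\log(2/b)$ times.
\end{proof}

\section{The nondegenerate case}\label{snd}

Here we assume \eqref{nd}. Zero is then an eigenvalue of multiplicity eight for every $K\in\mathcal C$. By compactness, we can fix $\delta\in(0,1/4]$ such that no exponent $\gamma_i^\pm$ of any $K\in\mathcal C$ lies in $[-2\delta,2\delta]\setminus\{0\}$.

\begin{lemma}\label{ann}
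For every $\vartheta\in(0,1)$ there is $T\in\mathbb N$ such that, in any $(1/T)$-neck, and whenever $(y,2^{T-j})$ is $4^{-T}$-full,
\[
\beta_j(y)\le\vartheta\sum_{q=0}^T\sum_{l=-q}^T2^{-\delta(q+|l|)}\fint_{B_{2^{q-j}}(y)}\beta_{j+l} .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $T\to\infty$. In this proof constants may depend on $\vartheta$. After translating, rescaling and shifting the indices, we may assume that $y=0$, $j=0$ and $\zeta_0(0)=0$. Along a subsequence $E\to K\times\R^k$, and each cell $(y,l)$ converges to $(0,y)+2^{-l}Q$. Put
\[
w:=\frac{\nu_y+D\zeta_0(0)^T\nu_x}{\beta_0(0)},\qquad\hat\beta_l:=\frac{\beta_l}{\beta_0(0)} .
\]
The components of $w$ are normal components of constant vectors. They therefore solve the linearized Euler--Lagrange equation, whose coefficients converge smoothly to those of the Jacobi equation of $\mathbf C$.

By assumption, $\fint_{B_{2^q}}\hat\beta_l\le c2^{\delta(q+|l|)}$ for $0\le q\le T$ and $-q\le l\le T$. Choose $y_0=0$ and $y_q\in B_{2^q}$ with $\hat\beta_{-q}(y_q)\le c2^{2\delta q}$. Given $y\in B_{2^q}$, we apply \eqref{nb} along the chain of cells
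\[
(0,0),\ (y_1,-1),\ \dots,\ (y_q,-q),\ (y,-q),\ (y,-q+1),\ \dots,\ (y,l).
\]
It shows that on the cell $(y,l)$
\[
|w|\le c2^{2\delta q}+c\sum_{i=-q}^l\hat\beta_i(y).
\]
The average of the right-hand side over $y\in B_{2^q}$ is at most $c2^{2\delta q}(1+2^{\delta l})$. So $w$ is locally bounded, and a subsequence converges smoothly to an $\R^k$-valued Jacobi field, still called $w$, with
\[
\fint_{B_R}\sup_\omega|w(r\omega,y)|\,dy\le cR^{2\delta}(1+r^{-\delta})\qquad\text{for }R\ge\max\{1,r\}.
\]
By Lemma \ref{liou}, $w$ does not depend on $y$, and then $|w|\le c(r^{-\delta}+r^{2\delta})$. By the choice of $\delta$, it has degree zero. By \eqref{nd}, each of its components has the form $a\cdot\nu$.

We now differentiate $\mathcal B(E_0(y))=0$ at $y=0$, divide by $\beta_0(0)$ and pass to the limit. This gives $\mathcal B'(w)=0$, so $w=0$ by \eqref{center}. But $\sup_Q|w|=1$, a contradiction.
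\end{proof}

\begin{proof}[Proof of Proposition \ref{neck} under \eqref{nd}]
Let $X:=\sum_j\int_{W_j}\beta_j<\infty$. In Lemma \ref{ann}, the ball on which $\beta_{j+l}$ is averaged lies in $W_{j+l}$. We integrate that lemma where it applies, and use $\beta_j\le\varsigma$ and Lemma \ref{count} elsewhere. This gives
\[
X\le c\vartheta X+c(T)\varsigma ,
\]
where the first constant does not depend on $T$. Fixing $\vartheta$ small and $\eta_1\le1/T$, we get $X\le c\varsigma$. The first estimate in \eqref{nk} follows. So does the second, because the slopes $D\zeta_j$ are bounded and $|D\zeta_J-D\zeta_0|\le c\sum_{j\le J}\beta_j$ by \eqref{nb}.
\end{proof}

\section{The degenerate case}\label{sd}

In this section $k=1$, and we do not assume \eqref{nd}. We fix
\[
m:=100,\qquad s:=m-\tfrac12 .
\]
Let $\psi$ be smooth, odd and nondecreasing, with $\psi(t)=t$ on $[0,c_1]$ and $\psi=2c_1$ on $[3c_1,\infty)$. We let $U_j(y)\colon Q\to\R$ be the composition of $\psi$ with the signed distance from $\partial E_j(y)$. We take $c_1<2^{-m-1}$ so small that $U_j(y)$ is smooth when $\eta$ is small. For any given $p$, these functions are bounded in $C^p$ with respect to $(2^jy,z)$ once $\eta$ is small enough. Since $K\times\R$ is invariant under dilations and axial translations, Lemma \ref{cpt} also gives
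\begin{equation}\label{slow}
\|U_{j+1}(y)-U_j(y)\|+2^{-jm}\|\partial_y^mU_j(y)\|\to0\qquad\text{uniformly as }\eta\to0 .
\end{equation}
Here and below $\|\cdot\|$ is the norm of $C^0(Q)$.

\subsection{Linearization of high order differences}
By a \emph{smooth operation} we mean a map between smooth functions, or vectors, built in finitely many steps from differentiation, composition, integration and the implicit function theorem. Its differentials are bounded in each $C^p$ norm in terms of finitely many norms of the arguments. It may depend on $\Phi$, with uniform bounds. The examples we need are the passages between graphs and distance functions, the computation of centers, and the Euler--Lagrange operator.

Consider a sequence $\mu\to0$, and sequences $f^0,\dots,f^m$ of functions converging smoothly to the same limit. We omit the index of the sequence, and write $\Delta^qf$ for the $q$-th forward difference of $a\mapsto f^a$ at $a=0$. We call $(f^a)$ \emph{regular} if, locally in every $C^p$ norm,
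\[
\Delta^qf=O(\mu^{\min\{q,s\}-\delta})\qquad\text{for }1\le q\le m\text{ and all }\delta>0 .
\]
By interpolation, it suffices to check this in $C^0$.

\begin{lemma}\label{lin}
Let $(f^a)$ be regular, and let $\mathcal F$ be a smooth operation defined near its limit. Then $(\mathcal F(f^a))$ is regular and, locally in every $C^p$ norm,
\[
\Delta^m\mathcal F(f)=D\mathcal F(f^0)\Delta^mf+o(\mu^s).
\]
\end{lemma}

\begin{proof}
Let $g(t):=\sum_{q<m}\binom tq\Delta^qf$. Then $g(a)=f^a$ for $a<m$, and $f^m-g(m)=\Delta^mf$. On $[0,m]$ we have $\partial_t^qg=O(\mu^{q-\delta})$ for $1\le q\le m$ and all $\delta>0$. By the chain rule the same bound holds for $\partial_t^q\mathcal F(g)$, hence for $\Delta^q\mathcal F(g)$. It remains to observe that
\[
\mathcal F(f^m)-\mathcal F(g(m))=D\mathcal F(f^0)\Delta^mf+O(\mu^{s+1-\delta}).\qedhere
\]
\end{proof}

\subsection{Smoothness along the axis}
Fix $\delta_0\in(0,1/100]$ with $\gamma_1^++\delta_0<\gamma_2^+$ for all $K\in\mathcal C$, and put $\sigma(K):=1-\gamma_1^+-\delta_0$. This function is continuous on $\mathcal C$, and
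\begin{equation}\label{sig}
2.99\le\sigma<3.5,\qquad1-\sigma\ne\gamma_i^\pm\quad\text{for all }i .
\end{equation}
Suppose that, for some integer $L\ge0$,
\begin{equation}\label{full}
E_{(\zeta(y),y),r}\text{ is $\eta$-cylindrical for }|y|\le200,\ 2^{-L}\le r\le1 .
\end{equation}
For $r=2^{-j}$, select a cone $K$ as in the definition of $\eta$-cylindrical, and put $\sigma_j(y):=\sigma(K)$. We define
\[
H_0(y):=(1-|y|)_+,\qquad H_{j+1}(y):=\inf_{|y'|\le200}\big(2^{-\sigma_j(y')/s}H_j(y')+|y-y'|\big).
\]
These functions are $1$-Lipschitz. Using $H_j(y')+|y-y'|\ge H_j(y)$, we find for $|y|<1$
\begin{equation}\label{H}
\inf_{|y'-y|\le H_j(y)}2^{-\sigma_j(y')/s}\le\frac{H_{j+1}(y)}{H_j(y)}\le2^{-\sigma_j(y)/s}.
\end{equation}
The next lemma says that $U_j$ varies only over the length $H_j$, which is much larger than $2^{-j}$ away from $y=\pm1$. We write $\Delta_h$ for the forward difference in $y$ with step $h$.

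\begin{lemma}\label{key}
If \eqref{full} holds and $\eta$ is small enough, independently of $L$, then
\begin{equation}\label{claim}
\|\Delta_h^mU_j(y)\|\le\Big(\frac h{H_j(y)}\Big)^s\qquad\text{for }|y|<1,\quad0\le j\le L,\quad2^{-2.99L/s}\le h\le1 .
\end{equation}
\end{lemma}

\begin{proof}
We take counterexamples with $\eta\to0$ and argue in four steps.

\subsubsection*{Step 1: an extremal step}
The maximum of $\|\Delta_h^mU_j(y)\|(H_j(y)/h)^s$ over $|y|\le1$ and $j\le L$ is continuous in $h$. It is smaller than one at $h=1$, by the choice of $c_1$. Let $h$ be the largest step for which it equals one. Then \eqref{claim} holds for all steps in $[h,1]$, with equality for the step $h$ at some $(y_0,j)$. Put
\[
H:=H_j(y_0),\qquad\mu:=h/H,\qquad\text{so that}\quad\|\Delta_h^mU_j(y_0)\|=\mu^s<1 .
\]
For $1\le q<m$, $h\le t\le1$, $|y|<1$ and $i\le L$, we have
\begin{equation}\label{mar}
\|\Delta_t^qU_i(y)\|\le c\,(t/H_i(y))^q .
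\end{equation}
This is trivial if $t\ge H_i(y)/(4m)$. Otherwise it follows by downward induction on $q$, iterating Marchaud's inequality
\[
\|\Delta_t^qU_i(y)\|\le2^{-q}\|\Delta_{2t}^qU_i(y)\|+c\max_{0\le a<q}\|\Delta_t^{q+1}U_i(y+at)\|
\]
until the step exceeds $H_i(y)/(4m)$. The resulting geometric sum is bounded because $\min\{q+1,s\}>q$.

\subsubsection*{Step 2: the cone is asymptotically constant}
By \eqref{slow}, $\mu^s\le o(1)(2^jH)^m\mu^m$. Hence $2^jH\to\infty$. It follows that $j\to\infty$, and $H\le2^{-2.99j/s}\to0$ by \eqref{H}.

Fix $R\ge1$, and then a large integer $T$. On $I:=[y_0-RH,y_0+RH]$ we have $H_{j-T}\ge(2^{2.99T/s}-R)H$. Comparing each point of $I$ with $y_0+(R+1)H$ by \eqref{mar}, we get
\[
\sup_{y\in I}\|U_{j-T}(y)-U_{j-T}(y_0)\|\le\frac{cR}{2^{2.99T/s}-R}.
\]
We apply \eqref{slow} a fixed number of times, pass to the limit along the sequence, and then let $T\to\infty$. For each fixed $l\in\mathbb Z$, as long as $j+l\le L$, this gives
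\begin{equation}\label{osc}
\sup_{y\in I}\|U_{j+l}(y)-U_j(y_0)\|\to0 .
\end{equation}
With $l=0$ and $R=m$ we obtain $\mu\to0$. Since $\mu\ge2^{-2.99(L-j)/s}$, also $L-j\to\infty$.

Along a subsequence, $E_j(y_0)\to K\times\R$. By \eqref{osc}, $\sigma_{j+l}\to\sigma:=\sigma(K)$ uniformly on $I$. Since $2^{-j}=o(H)$, we deduce from \eqref{H} that
\begin{equation}\label{ratio}
H_{j+l}(y_0+2^{-j}y)/H\to2^{-\sigma l/s}\qquad\text{for all }y\in\R,\ l\in\mathbb Z .
\end{equation}

\subsubsection*{Step 3: linearization}
For $a=0,\dots,m$, the sets $F^a:=E_j(y_0+ah)$ converge to $K\times\R$. Write their boundaries as normal graphs of functions $u^a$ over an exhaustion of $\mathbf C$. For fixed $y\in\R$ and $l\in\mathbb Z$, put
\[
V^a:=U_{j+l}(y_0+2^{-j}y+ah),\qquad\xi^a:=2^j\big(\zeta_{j+l}(y_0+2^{-j}y+ah)-\zeta_j(y_0+ah)\big).
\]
By Step 1 and \eqref{ratio}, the family $(V^a)$ is regular and $\|\Delta^mV\|\le(2^{\sigma l}+o(1))\mu^s$. On
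\[
Q_{y,l}:=\mathbf C\cap\big((0,y)+2^{-l}\{(x,y')\colon1/6<|x|<6,\ |y'|<6\}\big),
\]
the function $u^a$ is obtained from $(V^a,\xi^a)$ by a smooth operation, namely by solving
\begin{equation}\label{impl}
V^a\big(2^l(z+u^a(z)\nu(z)-(\xi^a,y))\big)=0 .
\end{equation}
Conversely, call $(y',l')$ a neighbor of $(y,l)$ if $|l-l'|\le1$ and $|y-y'|\le2^{-l}$. The equation of the center gives $\xi^a$ as a smooth operation applied to the restriction of $u^a$ to $Q_{y',l'}$, for any neighbor.

For $(y,l)=(0,0)$ we have $\xi^a=0$. Moving from neighbor to neighbor and using Lemma \ref{lin}, we see that $(u^a)$ and all the families $(\xi^a)$ are regular. The same lemma, applied to \eqref{impl}, gives on $Q_{y,l}$
\begin{equation}\label{cell}
\big|\Delta^mu-(\nu_x+o(1))\cdot\Delta^m\xi\big|\le c2^{(\sigma-1)l}\mu^s+o(\mu^s).
\end{equation}
If $\Delta^mu=O(\mu^s)$ on $Q_{y',l'}$ for a neighbor, then \eqref{cell} on the overlap shows that $\Delta^m\xi=O(\mu^s)$. Therefore $\Delta^mu=O(\mu^s)$ on $Q_{y,l}$, and by induction this holds locally on $\mathbf C$.

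All the $u^a$ solve the same Euler--Lagrange equation. By Lemma \ref{lin}, $\Delta^mu$ solves its linearization at $u^0$ up to an error $o(\mu^s)$. So a subsequence of $\mu^{-s}\Delta^mu$ converges smoothly to a Jacobi field $w$ on $\mathbf C$. In the same way, the identities $\mathcal B(F^a)=0$ give $\mathcal B'(w)=0$.

\subsubsection*{Step 4: conclusion}
By \eqref{cell}, there are $b_{y,l}\in\R^8$ with $|w-b_{y,l}\cdot\nu|\le c2^{(\sigma-1)l}$ on $Q_{y,l}$. For neighbors, it follows that $|b_{y,l}-b_{y',l'}|\le c2^{(\sigma-1)l}$. Since $\sigma>1$, these vectors converge as $l\to-\infty$ to a vector $b$ independent of $y$, and
\[
|w-b\cdot\nu|\le cr^{1-\sigma}\qquad\text{on }\mathbf C .
\]
Lemma \ref{liou} and \eqref{sig} give $w=b\cdot\nu$, and then $w=0$ by \eqref{center}. Finally, $U_j(y_0+ah)$ is obtained from $u^a$ by a smooth operation. Hence $\|\Delta_h^mU_j(y_0)\|=o(\mu^s)$ by Lemma \ref{lin}, which contradicts Step 1.
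\end{proof}

\subsection{A second order excess}
The vector $2^je_j(y)$ is obtained from $U_j(y)$ by a smooth operation. Moreover, $|\partial_yU_j|=2^j|\nu_y+\zeta_j'\cdot\nu_x|$ on $\partial E_j(y)$. So there is an absolute integer $p$ such that, on $W_j$,
\begin{equation}\label{G}
\beta_j^2+2^{-j}|e_j''|\le c\,\mathfrak G_j,\qquad\mathfrak G_j:=2^{-2j}\big(\|\partial_y^2U_j\|_{C^p(Q)}+\|\partial_yU_j\|_{C^p(Q)}^2\big)\le c .
\end{equation}

\begin{lemma}\label{dec}
For $\eta$ small, the following holds in every $\eta$-neck. If $l\ge0$ and $(y,2^{l-j})$ is $2^{-1.85l}$-full, then $\mathfrak G_j(y)\le c2^{-1.88l}$.
\end{lemma}

\begin{proof}
We may assume that $l$ is large. After rescaling, $y=0$, $j=l$, and \eqref{full} holds with $L=\lfloor1.85l\rfloor$. Put $\rho:=2^{-l}$ and $h:=2^{-2.99L/s}$. Fix $\varphi\in C_c^\infty((1,2))$ with integral one, and decompose
\[
U_l=g+b,\qquad b(y):=\int\varphi(t)\,\Delta_{th}^mU_l(y)\,dt .
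\]
Since $m$ is even, $g$ is a combination of convolutions of $U_l$ with smooth kernels at scale $h$. Thus $\|\partial_y^ig\|_{C^p(Q)}\le ch^{-i}$ for $i=1,2$.

For $|y|\le\rho$, \eqref{H} gives $H_l(y)\ge\rho^{3.5/s}/2$. By Lemma \ref{key},
\[
\|b(y)\|\le c2^{-2.99L}\rho^{-3.5}\le c\rho^2 .
\]
For $\eta$ small, $b$ is bounded in $C^{50(p+2)}$ with respect to $(y/\rho,z)$. By interpolation, its $C^{p+2}$ norm in these variables is at most $c\rho^{1.96}$. We conclude that
\[
\mathfrak G_l(0)\le c(\rho/h)^2+c\rho^{1.96}\le c\rho^{1.88},
\]
because $2\cdot2.99\cdot1.85/s<0.12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neck} for $k=1$]
For $y\in W_j$, let $l\ge0$ be the first integer for which $(y,2^{l-j})$ is not $2^{-1.85l}$-full. Then $\mathfrak G_j(y)\le c2^{-1.88l}$, by Lemma \ref{dec} if $l\ge1$ and by \eqref{G} if $l=0$. Lemma \ref{count} gives
\begin{equation}\label{carl}
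\sum_j\int_{W_j}\mathfrak G_j\,dy\le c\sum_{l\ge0}(l+1)\,2^{1.85l}\,2^{-1.88l}\le c .
\end{equation}
It is here that $k=1$ is essential. By \eqref{G}, the first estimate in \eqref{nk} follows.

Take cut-off functions $\chi_j$ with values in $[0,1]$, supported in $W_j$ and equal to one near $\{\dd\le2^{-j}\}$, with $|\chi_j^{(i)}|\le c2^{ij}$ for $i=1,2$. Put $f_j:=\chi_je_j$. Then $|f_j|\le\varsigma2^{-j}$, and $|f_j'|\le c\varsigma$ by \eqref{nb}. The sets $\{2^{-j}<\dd\le2^{1-j}\}$ are disjoint, so \eqref{G} and \eqref{carl} give $\sum_j2^{-j}\int|f_j''|\le c$. Integrating by parts,
\[
\int\Big|\sum_jf_j'\Big|^2dy\le2\sum_{i\le j}\int|f_i''|\,|f_j|\,dy\le4\varsigma\sum_i2^{-i}\int|f_i''|\,dy\le c\varsigma .
\]
On $\{\dd\le1\}$ we have $\sum_jf_j'=\zeta_J'-\zeta_0'+f_J'+f_{J+1}'$. This proves the second estimate in \eqref{nk}.
\end{proof}

\section{Exit times and coverings}

From now on we assume that $k\le1$ or that \eqref{nd} holds. We begin with a form of the cone splitting principle.

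\begin{lemma}\label{split}
Given $t_*\ge0$ and $\eta,\alpha>0$, the following holds for all small $\kappa>0$. Assume that $E\in\M_\kappa$, $0\in S_\kappa$ and $\Theta(0,1)\le t_*+\kappa$, and that $E$ is not $\eta$-close to a cylinder. Then $\{z\in\bar B_{10}\colon\theta(z,\alpha)>t_*-\kappa\}$ lies within distance $\alpha$ of an affine $(k-1)$-plane, provided that $\alpha<1$.
\end{lemma}

\begin{proof}
Otherwise we let $\kappa\to0$. We obtain $E\in\M_0$, singular at $0$, which is not a cylinder. We also obtain affinely independent points $z_0,\dots,z_k$ with $\theta(z_i,\alpha)=\theta(z_i,1)=t_*\ge1$. By the monotonicity formula and \eqref{uc}, $E$ is a cone about each $z_i$. Up to a rigid motion, it is the product of a minimizing cone in $\R^8$ with $\R^k$. Being singular at $0$, it is a cylinder, a contradiction.
\end{proof}

\begin{proposition}\label{cover}
For every $t_*\ge0$ there are $\kappa,c_*>0$ with the following property. Let $t_*<t<t'<t_*+\kappa$, and let $\eps$ be small, depending also on $t,t'$. Suppose that
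\[
E\in\M_\eps,\qquad0\le\rho\le1,\qquad0\in S_\rho,\qquad\Theta(0,1)\le t .
\]
Then $S:=S_\rho\cap B_1$ is covered by a set $G$ and by two countable families $\mathcal L$ and $\mathcal U$ of balls $B_r(p)$, with $p\in S$ and $\rho\le r\le1/2$, such that:
\begin{itemize}
\item[(i)] $G$ is covered by $c_*\rho^{-k}$ balls of radius $\rho$ if $\rho>0$, and lies in a $k$-dimensional Lipschitz graph if $\rho=0$;
\item[(ii)] $\Theta(p,r)\le t_*-\kappa$ for the balls of $\mathcal L$, and $\sum_{\mathcal L}r^k\le c_*$;
\item[(iii)] $\Theta(p,r)\le t'$ for the balls of $\mathcal U$, and $\sum_{\mathcal U}r^k\le1/2$.
\end{itemize}
\end{proposition}

\begin{proof}
Starting from $\eta_1$ in Proposition \ref{neck}, we choose small constants $\tau$, $\eta$ and $\alpha$, in this order and depending only on $n$. We then take $\kappa\le\min\{\eta,\alpha,1/4\}$ as in Lemma \ref{split}, with $(t_*,t_*+\kappa)\cap\mathcal D=\emptyset$. The number $\eps\le\kappa$ is chosen last. Put $t'':=(t+t')/2$. We may assume that $\rho\le\kappa$, since otherwise we can take $G=S$.

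\subsubsection*{Step 1: noncylindrical balls}
Suppose that $p\in S$, $\rho\le\kappa r$ and $\Theta(p,r)\le t''$, and that $E_{p,r}\in\M_\eps$ is not $\eta$-close to a cylinder. Cover $S\cap B_{5r}(p)$ by balls of radius $\alpha r$, with centers in this set at mutual distance at least $\alpha r$. By \eqref{amon}, each of them has $\Theta\le t'$. We put those with $\Theta\le t_*-\kappa$ in $\mathcal L$, and the others in $\mathcal U$.

By Lemma \ref{split}, the centers of the latter lie within $11\alpha r$ of a $(k-1)$-plane, so there are at most $c\alpha^{1-k}$ of them. The contributions to the sums in (ii) and (iii) are therefore at most
\begin{equation}\label{sub}
c\alpha^{-8}r^k\qquad\text{and}\qquad c\alpha r^k .
\end{equation}
If $E$ itself is not $\eta$-close to a cylinder, this concludes the proof. Otherwise we rotate so that $E$ is $\eta$-cylindrical.

\subsubsection*{Step 2: exit radii}
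The \emph{slope} of a cylinder is the linear map $\R^k\to\R^8$ whose graph is its axis. We assign it infinite norm if the axis is not a graph. For $p=(x_p,y_p)\in S$, let $r_p$ be the largest $r\in\{1/2,1/4,\dots\}$ at which one of the following occurs:
\begin{enumerate}
\item $\kappa r<\rho$;
\item $\Theta(p,r)>t''$;
\item $E_{p,r}$ is not $\eta$-close to a cylinder;
\item $E_{p,r}$ is $\eta$-close to a cylinder whose slope has norm at least $\tau$.
\end{enumerate}
The \emph{type} of $p$ is the first condition in the list that holds at $r_p$. If there is no such radius, we put $r_p=0$. In every case $r_p\ge\rho/(2\kappa)$. If $r_p>0$, then $\Theta(p,r_p)\le t''+o_\eps(1)$ by \eqref{amon}.

For $r>0$ with $r_p\le r\le2$,
\begin{equation}\label{cyl}
E_{p,r}\text{ is $o_\eta(1)$-close to a cylinder whose slope has norm at most }\tau .
\end{equation}
If $r<1/2$, this follows by considering the dyadic radius in $(r,2r]$. If $r\ge1/2$, it holds because $p\in S_\kappa$ lies within $o_\eta(1)$ of $\{0\}\times\R^k$, by Lemma \ref{cpt}.

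Let $p\ne q$ be points of $S$ with $r:=|p-q|\ge r_p$. Then $r_E(q)\le2\kappa r$, so $(q-p)/r$ is within $o_\eta(1)$ of the axis in \eqref{cyl}. For $\eta$ small,
\begin{equation}\label{lip}
|x_p-x_q|\le2\tau|y_p-y_q| .
\end{equation}
In particular $\{r_p=0\}$ lies in a Lipschitz graph, and we include it in $G$.

By Vitali's lemma, there is a countable set $P\subset\{r_p>0\}$ such that the balls $B_{r_p}(p)$, $p\in P$, are disjoint and the balls $B_{5r_p}(p)$ cover the rest of $S$. By \eqref{lip}, $|y_p-y_q|\ge(r_p+r_q)/2$ for distinct $p,q\in P$. Hence the balls $D_p:=B_{r_p/4}(y_p)\subset\R^k$ are disjoint, and
\begin{equation}\label{pack}
\sum_{p\in P}r_p^k\le c .
\end{equation}

\subsubsection*{Step 3: few balls exit by tilting}
Let $P'\subset P$ be finite and nonempty. Let $\zeta$ be a $2\tau$-Lipschitz map with $\zeta(y_p)=x_p$ on $P'$, and put
\[
\dd(y):=\min_{p\in P'}\big(r_p+|y-y_p|\big).
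\]
Suppose that $\dd(y)/10\le r\le1$. We apply \eqref{cyl} at a point $p$ attaining the minimum, with radius $\max\{r,r_p\}\le10r$. It shows that $E_{(\zeta(y),y),r}$ is $o_\eta(1)$-close to a cylinder with slope of norm at most $\tau$, translated by at most $30\tau$. For $\tau$ and then $\eta$ small, $(E,\zeta,\dd)$ is therefore an $\eta_1$-neck.

For such a translated cylinder, all centers lie on the axis and the excess vanishes. By Lemma \ref{cpt}, it follows that $\varsigma=o_\eta(1)$, and that $D\zeta_j$ is within $o_\eta(1)$ of the slope of the approximating cylinder.

On $D_p$, $p\in P'$, we have $r_p/4\le\dd\le5r_p/4$, so $2^{-J}$ is comparable to $r_p$. If $p$ has type 4, then $|D\zeta_J-D\zeta_0|\ge\tau/2$ on $D_p$. Since $P'$ is arbitrary, the second estimate in \eqref{nk} gives
\begin{equation}\label{ty4}
\sum_{p\in P\text{ of type }4}r_p^k\le\tau^{-2}o_\eta(1).
\end{equation}

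\subsubsection*{Step 4: few balls exit by gaining density}
We claim that there is $L\in\mathbb N$, depending on $t_*,t,t'$ but not on $E$ or $P'$, such that the following holds for $\eps$ small. If $p\in P'$, $y\in D_p$ and $r_p<2^{-j}\le1/2$, then
\begin{equation}\label{drop}
\beta_j(y)\le1/L\ \Longrightarrow\ \Theta(p,2^{-j-l})<t\text{ for some }l\in\{1,\dots,L\}.
\end{equation}
If not, let $L\to\infty$ and $\eps\to0$. Along a subsequence, the sets $E_{p,2^{-j}}$ converge to some $F\in\M_0$ with $0\in\partial F$ and $\Theta_F(0,1)\le t''$. Since the excess tends to zero, \eqref{uc} shows that $F$ is invariant along a $k$-plane. Its density at $0$ thus belongs to $\mathcal D$. Being at most $t''$, it is at most $t_*$. By monotonicity, $\Theta_F(0,r)$ tends to this density as $r\to0$. So $\Theta_F(0,2^{-l})<t$ for some $l\ge1$, and the same is true along the sequence. This contradiction proves the claim.

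Now let $p\in P'$ have type 2. By \eqref{amon}, $\Theta(p,1/2)\le t+o_\eps(1)$, and halving the radius increases $\Theta(p,\cdot)$ by at most $o_\eps(1)$. Since $\Theta(p,r_p)>t''$, there is $I_\eps$, tending to infinity as $\eps\to0$, such that
\[
2^ir_p\le1/2\quad\text{and}\quad\Theta(p,2^ir_p)\ge t\qquad\text{for }0\le i\le I_\eps .
\]
By \eqref{drop}, $\beta_j>1/L$ on $D_p\subset W_j$ for at least $I_\eps-L$ values of $j$. The first estimate in \eqref{nk} gives
\begin{equation}\label{ty2}
\sum_{p\in P\text{ of type }2}r_p^k\le\frac{cL^2}{I_\eps-L}=o_\eps(1).
\end{equation}

\subsubsection*{Step 5: the covering}
If $p\in P$ has type 1, we add $B_{5r_p}(p)$ to $G$. Here $r_p$ is comparable to $\rho/\kappa$, so (i) follows from \eqref{pack}. If $p$ has type 3, we apply Step 1 with $r=r_p$. If $p$ has type 2 or 4, we cover $S\cap B_{5r_p}(p)$ by at most $c$ balls of radius $r_p/2$ centered in this set, and put them in $\mathcal U$. They satisfy $\Theta\le t'$ by \eqref{amon}.

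Now (ii) follows from \eqref{sub} and \eqref{pack}. Using also \eqref{ty4} and \eqref{ty2}, we get
\[
\sum_{\mathcal U}r^k\le c\alpha+c\tau^{-2}o_\eta(1)+o_\eps(1),
\]
which is at most $1/2$ for $\eta$, $\alpha$ and $\eps$ small.
\end{proof}

\section{Measure bounds and rectifiability}

Since $t'>t$, iterating Proposition \ref{cover} would not keep the density below a fixed level. We use the following lemma instead.

\begin{lemma}\label{iter}
Let $\Nn_i\colon\R\to[0,\infty)$ be nondecreasing functions which vanish on $(-\infty,0)$, with $\Nn_i=\Nn_i(\Lambda)>0$ on $[\Lambda,\infty)$. Then there is $t_*\ge0$ for which no $\kappa,c_*>0$ satisfy
\begin{equation}\label{rec}
\Nn_i(t)\le\tfrac12\Nn_i(t')+c_*\Nn_i(t_*-\kappa)+o(\Nn_i(\Lambda))\qquad\text{as }i\to\infty
\end{equation}
for all $t_*<t<t'<t_*+\kappa$.
\end{lemma}

\begin{proof}
By Helly's theorem, a subsequence of $\Nn_i/\Nn_i(\Lambda)$ converges pointwise to a nondecreasing function $f$ with $f(\Lambda)=1$. Let $t_*:=\inf\{t\colon f(t)>0\}$. Then \eqref{rec} would give $0<f(t)\le f(t')/2$. This is impossible when $t$ is a continuity point of $f$ and $t'\downarrow t$.
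\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Let $N_\rho(X)$ be the least number of balls of radius $\rho$ that cover $X$. For $\rho_0>0$, and with $\sup\emptyset=0$, define
\[
\Nn_{\eps,\rho_0}(t):=\sup\big\{\rho^kN_\rho(S_\rho\cap B_1)\colon E\in\M_\eps,\ \rho_0\le\rho\le1,\ 0\in S_\rho,\ \Theta(0,1)\le t\big\}<\infty .
\]
We rescale each ball in Proposition \ref{cover} to unit size. For $t_*<t<t'<t_*+\kappa$ and $\eps$ small, this gives
\[
\Nn_{\eps,\rho_0}(t)\le\tfrac12\Nn_{\eps,\rho_0}(t')+c_*\Nn_{\eps,\rho_0}(t_*-\kappa)+c_* .
\]
By Lemma \ref{iter}, there are no sequences $\eps_i\to0$ and $\rho_i>0$ with $\Nn_{\eps_i,\rho_i}(\Lambda)\to\infty$. Hence there is $\eps\equiv\eps(n)>0$ such that $\Nn_{\eps,\rho_0}(\Lambda)\le c$ for all $\rho_0$.

Take $N=\lfloor1/\eps\rfloor$, and let $E$ be as in the statement. If $\rho>\eps$, the covering estimate is trivial. Otherwise we cover $S_\rho\cap B_1$ by at most $c\eps^{-n}$ balls $B_\eps(p)$ centered in this set, and apply the last bound to $E_{p,\eps}\in\M_\eps$. This proves the covering estimate. The volume bound follows at once. The bound on $A$ follows from $\{|A|>1/\rho\}\subset S_\rho$ and the upper bound for the density ratios. \qed

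\subsection{Proof of Theorems \ref{t1} and \ref{t2}}
Since $\Sing E\subset S_\rho$ for all $\rho>0$, the measure bound follows from Theorem \ref{t3}.

To prove rectifiability, consider the sets $E\in\M_\eps$ with $0\in S_0$ and $\Theta(0,1)\le t$. Let $\Nn_\eps(t)$ be the supremum, over these sets, of the $\Hh^k$ measure of the purely $k$-unrectifiable part of $S_0\cap B_1$. It is finite for $\eps$ small, by the previous proof. We apply Proposition \ref{cover} with $\rho=0$. The set $G$ lies in a Lipschitz graph and contributes nothing, so
\[
\Nn_\eps(t)\le\tfrac12\Nn_\eps(t')+c_*\Nn_\eps(t_*-\kappa).
\]
By Lemma \ref{iter}, $\Nn_\eps(\Lambda)=0$ for some $\eps\equiv\eps(n)>0$. We decrease $\eps$ and increase $N$ accordingly. After rescaling, every singular point has a neighborhood in which $\Sing E$ is countably $k$-rectifiable, and this completes the proof. \qed

\end{document}
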